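\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\DeclareMathOperator{\Cov}{Cov}

\title{Critical percolation on tori and lattices of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that for every $d\geq 3$ the correlation length of bond percolation on $\Z^d$ is at most $\exp(C\log^2(1/|p-p_c|))$ on both sides of the critical point. The previous bound, due to Duminil-Copin, Kozma and Tassion, was $\exp(C|p-p_c|^{-2})$. We also prove that at $p_c$ the origin is connected to distance $R$ with probability $O((\log R)^{-c})$. As a corollary, the critical window of the $d$-dimensional torus on $n$ vertices has width at most $\exp(-c\sqrt{\log n})$. The proofs replace the open seeds of dynamic renormalisation by artificial connections that can be removed at polynomial cost.
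\end{abstract}
\maketitle

\section{Introduction}

For $d\geq 3$, let $\T_m^d$ be the torus $(\Z/m\Z)^d$, a $2d$-regular graph on $n=m^d$ vertices. Let $\T^d_{m,p}$ be its random subgraph in which edges are open independently with probability $p$, and let $L_1$ and $L_2$ be the orders of its two largest components. We write $\Pro_p$ for the same model on $\Z^d$, $p_c$ for its critical probability, and $\theta(p)$ for the probability that the cluster $\cC_0$ of the origin is infinite. Let $\La_R:=[-R,R]^d\cap \Z^d$. We ask how close to $p_c$ one can take $p$ and still see subcritical or supercritical behaviour.

For regular graphs without low-dimensional geometry, the answer is well understood. Benjamini asked for the width of the critical window of a random regular graph. Nachmias and Peres~\cite{NP} and Pittel~\cite{Pi} found it for fixed degree, and Joos and Perarnau~\cite{JP} for all degrees: the relative width is $n^{-1/3}$, and inside the window $L_1$ has order $n^{2/3}$. The same holds for tori of large dimension~\cite{BCHSS,HH}, where the scaling limit is also known~\cite{BN}. The results on tori rest on the lace expansion, which has been carried out on $\Z^d$ for $d\geq 11$~\cite{HS,FH}.

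Far less is known for $3\leq d\leq 10$. The width of the window is governed by the correlation length, which is predicted to grow like a power of $1/|p-p_c|$. Duminil-Copin, Kozma and Tassion~\cite{DKT} made the slab theorem of Grimmett and Marstrand~\cite{GM} quantitative and bounded the correlation length by $\exp(C|p-p_c|^{-2})$. This corresponds to a window of width $O((\log n)^{-1/2})$. To our knowledge the bound has not been improved, although the slab theorem now has a new proof~\cite{DERST}. At the critical point, Kozma and Nitzan~\cite{KN} reduced the conjecture $\theta(p_c)=0$ to an inequality for finite graphs, and $\theta(p_c)=0$ was proved in 2026~\cite{OA1,OA2}.

Our main result replaces the exponential bound by a quasi-polynomial one. Throughout, $c$ and $C$ denote positive constants that depend only on $d$ and may change from line to line.

\begin{theorem}\label{thm:main}
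Suppose $d\geq 3$. There exists $C$ such that the following holds for every sufficiently small $\eps>0$, with $N:=\exp(C\log^2(1/\eps))$.
\begin{enumerate}[\rm (i)]
\item If $|p-p_c|\geq\eps$, then $\Pro_p[0\con\partial\La_R,\ 0\ncon\infty]\leq 2d\,e^{-R/N}$ for every $R\in\N$.
\item If $p\leq p_c-\eps$, then $\Exp_p|\cC_0|\leq N$.
\item If $p\geq p_c+\eps$, then the slab $\Z^2\times[-N,N]^{d-2}$ almost surely has an infinite cluster.
\end{enumerate}
\end{theorem}

In particular, neither the correlation length nor the susceptibility can diverge like $\exp(|p-p_c|^{-a})$ for any $a>0$. The same method gives a rate of decay at $p_c$.

\begin{theorem}\label{thm:crit}
Suppose $d\geq 3$. There exist $c>0$ and $C\in\N$ such that for all sufficiently large $r$,
$$
\Pro_{p_c}[\La_r\con\partial\La_{r^C}]\leq 1-c\;.
$$
Moreover, $\Pro_{p_c}[0\con\partial\La_R]\leq C(\log R)^{-c}$ for $R\geq 2$, and $\theta(p_c+\eps)\leq C(\log(1/\eps))^{-c}$ for $0<\eps\leq 1/2$.
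\end{theorem}

We are not aware of a comparable rate for $3\leq d\leq 10$. Power laws are conjectured in both theorems, and we do not prove them.

\medskip

\textbf{The critical window.} For the torus we obtain the following.

\begin{corollary}\label{cor:torus}
Suppose $d\geq 3$. There exist $c,C>0$ such that, if $\exp(-c\sqrt{\log n})\leq\eps\leq c$ and $N:=\exp(C\log^2(1/\eps))$, then $\T^d_{m,p}$ satisfies the following with probability $1-o(1)$.
\begin{enumerate}[\rm (i)]
\item If $p=p_c-\eps$, then $L_1\leq N\log n$.
\item If $p=p_c$, then $L_1\leq n(\log n)^{-c}$.
\item If $p=p_c+\eps$, then $L_1=(1+o(1))\theta(p)n\geq \eps n/2$ and $L_2\leq N\log^d n$.
\end{enumerate}
\end{corollary}

\textbf{The method.} The arguments of~\cite{GM,KN} grow a cluster from seeds, which are completely open pieces of the lattice. A seed of diameter $r$ is exponentially unlikely, and this limits the bounds they give. We do not wait for seeds. We insert a sparse random family of \emph{hubs}, that is, vertex sets that are declared to be connected. A long cluster meets a hub, and the gluing inequality conjectured in~\cite{KN} lets it continue from there.

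The new step is the removal of the hubs. Like Aizenman and Grimmett~\cite{AG}, we compare them with a change of $p$, but we do so at polynomial cost. For Theorem~\ref{thm:crit} the cost is polynomial in $r$, and it is absorbed by the fluctuations in the number of open edges that the cluster sees. For Theorem~\ref{thm:main} we need a cost that is polynomial in $1/\eps$ and independent of $r$. This comes from a dichotomy. Either a dense symmetric subset of a box is well connected, and it serves as a cheap hub, or every long path contains many almost independent starting points, and no hubs are needed.

\medskip

\textbf{Organisation of the paper.} Section~\ref{sec:explo} describes the exploration process and reduces it to an estimate for one step. Section~\ref{sec:glue} contains the gluing inequality and two elementary lemmas. Section~\ref{sec:analy}, the core of the paper, proves two finite-size criteria. Section~\ref{sec:proof} deduces the results above.

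\section{The exploration process}\label{sec:explo}

Distances are measured in the $\ell^\infty$ norm, $\La_r(x):=x+\La_r$, and $\partial\La_r$ is the set of vertices of norm $r$. We write $\cC_A$ for the set of vertices connected to a set $A$, and $\cC_A^W$ for the same set after the vertices of $W$ have been deleted. The event $\cC_A=W$ depends only on edges with an endpoint in $W$. We use this fact and Harris' inequality freely.

Give the edges independent exponential clocks of mean $1$, and call an edge open at \emph{time} $t$ if its clock is at most $t$. We write $P_t:=\Pro_{1-e^{-t}}$ and $\theta_r(t):=P_t[0\con\partial\La_r]$. The critical time satisfies $t_c\leq\log 2$. We call $L\in\N$ a \emph{slab scale} at time $t$ if, for every $k\geq 1$,
$$
P_t[\La_L\con\La_L(kLe_1)\text{ in }R_k]\geq 1/2\;,\qquad\text{where } R_k:=[-L,(k+1)L]^2\times[-L,L]^{d-2}\;.
$$
In this case $\Z^2\times[-L,L]^{d-2}$ almost surely has an infinite cluster, and so $t\geq t_c$.

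By the Peierls argument, there is an absolute constant $\gamma\in(0,1)$ such that, for every $k$, site percolation of density $1-\gamma$ on $[0,k]^2$ joins $(0,0)$ to $(k,0)$ with probability at least $1/2$. We use this in the following standard form (see~\cite{GM}).
\begin{enumerate}
\item[($*$)] Declare $(0,0)$ examined and good. As long as possible, examine a new site of $[0,k]^2$ that has a good neighbour. If each examined site is good with probability at least $1-\gamma$ given the past, then $(k,0)$ becomes good with probability at least $1/2$.
\end{enumerate}
Let $\beta:=\gamma/12$, choose an integer $M\geq 2$ with $(1-\beta)^{M-1}\leq\beta$, and set
$$
\eta:=\frac{\beta}{16M}\;,\qquad \delta:=\frac{\eta}{4000d^3}\;,\qquad \kappa:=d2^d\;.
$$

We run the exploration in a \emph{model} at a scale $b\in\N$. A model consists of the edges of $\Z^d$ at some time and, optionally, of hubs of the following kind. Let $r$ divide $b$ and let $S\subseteq\La_{2r}$. Each \emph{cube} $rz+[0,r)^d$, $z\in\Z^d$, is open with some probability $\tau$. An open cube carries the hub $x+S$, where $x$ is uniform in the cube. The edges and the cubes are the \emph{variables} of the model, and they are all independent.

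An \emph{environment} for $z\in\Z^d$ fixes the values of some variables, none of which is contained in $\La_{3b}(z)$, so that all but finitely many variables are closed. Let $O:=\La_{10b}$. The model is \emph{absorbing} if, for every $z$ and every environment for $z$,
\begin{align}\label{eq:absorb}
\Pro[O\con\La_{2b}(z),\ O\ncon\La_b(z)]\leq\eta\;.
\end{align}
Identify $\Z^2$ with $\Z^2\times\{0\}^{d-2}$. The \emph{cell} with index $z\in\Z^2$ is $8bz+[-4b,4b)^d$, and its \emph{core} is $\La_b(8bz)$. A cube belongs to the cell that contains it, and an edge to the cell that contains its lexicographically smaller endpoint. The next lemma adapts the exploration and the stopping rule of~\cite{KN}.

\begin{lemma}\label{lem:explore}
Suppose a model at scale $b$ is absorbing. Let $L:=8Mb$ and $k\geq 1$. With probability at least $1/2$, the variables of the cells with index in $[0,kM]^2$ connect $O$ to $\La_b(kLe_1)$. In particular, if the model has no hubs, then $L$ is a slab scale.
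\end{lemma}

\begin{proof}
The cell of a site $v\in[0,k]^2$ is the one with index $Mv$. The \emph{corridor} between two adjacent sites consists of the $M-1$ cells between their cells. We reveal cells one at a time. An unrevealed cell is \emph{primed} if, with conditional probability at least $1-\beta$, its variables together with those already revealed connect $O$ to its core. A primed cell stays primed as long as it is unrevealed.

We maintain the following property. In the corridor from a good site to an unexamined one, the revealed cells form an initial segment and the next cell of the corridor is primed. This holds at the start with nothing revealed, because the cores of the cells adjacent to cell $0$ lie in $O$.

To examine $v$, choose a good neighbour $u$. Reveal the rest of the corridor from $u$ to $v$, and the cell of $v$. Then, for each unexamined neighbour $v'$ of $v$, follow the corridor from $v$ to $v'$, stopping if the current cell is primed and revealing it otherwise. Call $v$ good if the revealed variables connect $O$ to the core of its cell and we stopped in each of these corridors.

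Condition on the history before $v$ is examined, and fix $v'$. Let $\Gamma_0,\dots,\Gamma_s$, with $s\leq 2M$, be the consecutive cells from the primed cell of the corridor from $u$ to the last cell of the corridor to $v'$. They are all unrevealed. Let $E_j$ be the event that the variables of $\Gamma_0,\dots,\Gamma_j$ and those in the history connect $O$ to the core of $\Gamma_j$. Then $\Pro[E_0]\geq 1-\beta$.

Close all the variables that are not allowed in $E_{j+1}$. Move $z$ from the centre of $\Gamma_j$ to that of $\Gamma_{j+1}$ in eight steps of length $b$, and apply~\eqref{eq:absorb} after each step. This is possible since $\La_{3b}(z)\subseteq\Gamma_j\cup\Gamma_{j+1}$, and it gives $\Pro[E_j\setminus E_{j+1}]\leq 8\eta$. Hence all the $E_j$ hold with probability at least $1-2\beta$.

Whenever we reveal a cell $\Gamma_j$ that is not primed, $E_j$ holds with conditional probability less than $1-\beta$. So the probability that all the $E_j$ hold and we do not stop in the corridor to $v'$ is at most $(1-\beta)^{M-1}\leq\beta$. Thus each of the at most four requirements on $v$ fails with probability at most $3\beta$, and ($*$) applies.
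\end{proof}

We shall cross from $\La_{2b}(z)$ to $\La_b(z)$ in $3d$ moves. A \emph{face} of $\La_\ell$ is one of the $\kappa$ images of $\{\ell\}\times[0,\ell]^{d-1}$ under the symmetries of $\La_\ell$.

\begin{lemma}\label{lem:steer}
Suppose $w\in\N$ and $z\in\Z^d$. Let $\ell:=3dw$ and $b:=2\ell$. There are boxes $\La_{2b}(z)=B_0,B_1,\dots,B_{3d}=\La_b(z)$ such that, if $x$ is within distance $w$ of $B_{i-1}$, then $\La_\ell(x)\subseteq\La_{3b}(z)$ and $x+F\subseteq B_i$ for some face $F$ of $\La_\ell$.
\end{lemma}

\begin{proof}
Take $z=0$. Obtain $B_i$ from $B_{i-1}$ by adding $w$ to every half-width and then subtracting $\ell$ from the half-width in direction $i$ modulo $d$. The final half-widths are $4\ell+3dw-3\ell=b$. All half-widths are at least $\ell$, and those of $B_{i-1}$ are at most $5\ell-w$. Choose the face that moves coordinate $i$ modulo $d$ by exactly $\ell$ and moves every coordinate of $x$ in the direction of $0$. Moving a number $s$ in this direction by $a\in[0,\ell]$ gives a number of absolute value at most $\max\{|s|-a,\ell\}$.
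\end{proof}

Suppose that $S\subseteq\La_\ell$ is invariant under the symmetries of $\La_\ell$ and that $P_t[S\con\partial\La_\ell]\geq 1-\delta^\kappa$. By Harris' inequality, $S$ is connected in $\La_\ell$ to any given face with probability at least $1-\delta$. Therefore
\begin{align}\label{eq:face}
P_t[x+S\con B_i\text{ in }\La_{3b}(z)]\geq 1-\delta\quad\text{for every $x$ within distance $w$ of $B_{i-1}$}\;.
\end{align}

\section{The gluing inequality and other tools}\label{sec:glue}

The next lemma is a form of the inequality conjectured by Kozma and Nitzan~\cite{KN}. Neither the statement nor the idea of its proof is ours: the argument is reconstructed from our recollection of the connection inequality behind the proof of $\theta(p_c)=0$ in~\cite{OA1}, and it uses the resampling chain of~\cite{BHK}. We prove it in full, so that our results do not depend on an unrefereed source.

\begin{lemma}\label{lem:glue}
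Suppose the edges of a finite graph are open independently, with arbitrary probabilities. For all non-empty vertex sets $O,A,T$,
$$
\Pro[O\con A,\ O\ncon T]\leq\max_{a\in A}\Pro[a\ncon T]\;.
$$
\end{lemma}

\begin{proof}
Contracting $O$ to one vertex preserves the left side and does not increase the right side. We may assume that this vertex is not in $A$ and, by continuity, that all edge probabilities lie in $(0,1)$. Label the vertices so that $A=[q-1]$ and $O=\{q\}$, where $[k]:=\{1,\dots,k\}$.

For $k\in[q]$, let $D_k:=\{k\ncon[k-1]\}$ and define $h_k\in\R^q$ by $h_k(x):=\Pro[x\con k\mid D_k]$. Since $h_k(x)=0$ for $x<k$ and $h_k(k)=1$, these vectors form a basis. Let $\cK_k$ be the cone of non-negative combinations of $h_k,\dots,h_q$, with $\cK_{q+1}:=\{0\}$. We claim that, for every non-negative increasing function $f$ of the vertex sets disjoint from $[k-1]$,
\begin{align}
\big(\Cov(f(\cC_k),\mathbf 1_{x\in\cC_k}\mid D_k)\big)_{x\in[q]}&\in\cK_{k+1}\;,\label{eq:a}\\
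\big(\Exp[f(\cC_x);\ x\ncon[k-1]]\big)_{x\in[q]}&\in\cK_k\;.\label{eq:b}
\end{align}
We use downward induction on $k$. Statement~\eqref{eq:b} is trivial for $k=q+1$. Splitting according to the smallest label in $\cC_x$ writes its entries as $\sum_{j\geq k}\Exp[f(\cC_j)\mathbf 1_{x\in\cC_j};D_j]$. Hence~\eqref{eq:b} for $k$ follows from~\eqref{eq:a} for all $j\geq k$. It remains to deduce~\eqref{eq:a} for $k$ from~\eqref{eq:b} for $k+1$.

Write $U:=\cC_{[k-1]}$ and $U^W:=\cC^W_{[k-1]}$. Let $\bar f(W):=\Exp[f(\cC_k^W)]$ for sets $W\supseteq[k-1]$ that avoid $k$, and let $\Pi f(W):=\Exp[\bar f(U^W)]$ for sets $W\ni k$ that avoid $[k-1]$. Then $\bar f$ is decreasing and $\Pi f$ is increasing. Conditional on $D_k$, we have $\Exp[f(\cC_k)\mid U]=\bar f(U)$ and $\Exp[\bar f(U)\mid\cC_k]=\Pi f(\cC_k)$. Under this conditioning, therefore,
\begin{align}\label{eq:cov}
\Cov(f(\cC_k),\mathbf 1_{x\in\cC_k})=\Exp\big[\Cov(f(\cC_k),\mathbf 1_{x\in\cC_k}\mid U)\big]+\Cov(\Pi f(\cC_k),\mathbf 1_{x\in\cC_k})\;.
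\end{align}
The operator $\Pi$ is that of a finite Markov chain which moves from every state to $\{k\}$ with positive probability. So $\Pi^jf$ converges to a constant. By iterating~\eqref{eq:cov}, it suffices to show that its first term on the right lies in the closed cone $\cK_{k+1}$.

The inner covariance vanishes if $x\in U$, and otherwise it is the conditional mean of $(\bar f(U)-f(\cC_k))\mathbf 1_{x\notin\cC_k}$. We multiply by $\Pro[D_k]$ and condition on $\cC_x$. The term becomes $\Exp[g(\cC_x);\,x\ncon[k]]$, where, for $W$ disjoint from $[k]$,
$$
g(W):=\Exp\big[\bar f(U^W)-f(\cC_k^W);\ k\notin U^W\big]=\Exp\big[f(\cC_k^{U^W})-f(\cC_k^W);\ k\notin U^W\big]\;.
$$
In the last expression all clusters are taken in the same configuration; the equality holds because the value of $U^W$ gives no information on the edges that do not meet it. If $k\notin U^W$, then $\cC_k^W\subseteq\cC_k^{U^W}$, so the integrand is non-negative. Enlarging $W$ shrinks both $U^W$ and $\cC_k^W$. Hence $g$ is non-negative and increasing, and~\eqref{eq:b} for $k+1$ proves the claim.

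Choose $c_1,\dots,c_{q-1}$ so that the linear form $\phi(u):=u(q)-\sum_{a<q}c_au(a)$ vanishes on $h_1,\dots,h_{q-1}$. As $\phi(h_q)=1$, it is non-negative on $\cK_1$. For $k<q$, apply~\eqref{eq:a} to the indicator of meeting $\{k+1,\dots,q\}$. The resulting vector is a positive multiple of $h_k-\mathbf 1_{\{k\}}$, so $c_k=\phi(h_k-\mathbf 1_{\{k\}})\geq 0$. The vector $(\Pro[x\con A])_x$ equals $\sum_{j<q}\Pro[D_j]h_j$, so $\sum_a c_a=\Pro[q\con A]\leq 1$. Finally, \eqref{eq:b} with $k=1$ and the indicator of meeting both $A$ and $T$ gives $\Pro[q\con A,\,q\con T]\geq\sum_a c_a\Pro[a\con T]$. Subtracting, we obtain $\Pro[q\con A,\,q\ncon T]\leq\sum_ac_a\Pro[a\ncon T]$.
\end{proof}

Lemma~\ref{lem:glue} also holds in the presence of fixed hubs, since they can be contracted. The next lemma is a standard sprinkling estimate.

\begin{lemma}\label{lem:sprinkle}
Suppose each edge $e$ of a finite graph is taken at a time $t_e\leq 1$. Let $A,B$ be disjoint vertex sets and $\eps\in(0,1]$. Let $\Pro'$ be the law obtained by changing the time of every edge leaving $A$ to $\eps$. Then $\Pro'[A\ncon B]\leq\Pro[A\ncon B]^\eps$, and hence $\Pro'[A\con B]\geq\eps\,\Pro[A\con B]$.
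\end{lemma}

\begin{proof}
Let $Y$ be the number of edges between $A$ and $\cC_B^A$. By Jensen's inequality, $\Pro'[A\ncon B]=\Exp[e^{-\eps Y}]\leq\Exp[e^{-Y}]^\eps\leq\Pro[A\ncon B]^\eps$.
\end{proof}

By reflection in the hyperplane $x_1=y_1$ and Harris' inequality, every $y\in\La_s$ satisfies
\begin{align}\label{eq:reflect}
P_t[0\con 2y_1e_1\text{ in }\La_s\cup\La_s(2y_1e_1)]\geq P_t[0\con y\text{ in }\La_s]^2\;.
\end{align}
As in Cerf~\cite{Ce}, this gives polynomial bounds inside a box.

\begin{lemma}\label{lem:box}
Suppose $t\geq t_c/2$, $r\geq 2$ and $\theta_r(t)\geq r^{-2d}$. Then $P_t[x\con x'\text{ in }\La_{2r}]\geq r^{-C}$ for all $x,x'\in\La_r$.
\end{lemma}

\begin{proof}
For each $s\leq r$, some $y$ with $y_1=s$ is connected to $0$ in $\La_s$ with probability at least $\theta_r(t)/|\La_r|$. Go from $x$ to $x'$ one coordinate at a time, using~\eqref{eq:reflect} and at most one further edge for each coordinate, and apply Harris' inequality.
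\end{proof}

\section{Analysis of the exploration process}\label{sec:analy}

We now give two conditions under which a slab scale exists. The first does not require any increase of the time.

\begin{lemma}\label{lem:free}
There exists $A=A(d)\in\N$ such that the following holds for all sufficiently large $r$ and all $t\in[t_c/2,t_c]$. Let $w:=r^A$ and $\ell:=3dw$. If $P_t[\La_r\con\partial\La_\ell]\geq 1-\delta^\kappa$, then there is a slab scale at time $t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:explore}, it suffices to show that the model without hubs is absorbing at scale $b:=2\ell$. The hypothesis gives~\eqref{eq:face} with $S=\La_r$. It also gives $\theta_r(t)\geq 1/(2|\La_r|)$, so Lemma~\ref{lem:box} applies. Constants $C$ in this proof do not depend on $A$, and we take $A\geq 2$.

Fix $z$, an environment for $z$, and $i\in[3d]$. For $0\leq j\leq 11d$, let $X_j$ be the set of vertices within distance $w/2+2rj\leq w$ of $B_{i-1}$, and let $V_j:=|\cC_O\cap X_j|$. If $O\con B_{i-1}$, then $w/2\leq V_0\leq\dots\leq V_{11d}\leq Cw^d$, because $\cC_O$ is a connected subset of $\Z^d$ of diameter at least $20b$. Hence $V_{j+1}\leq w^{1/10}V_j$ for some $j<11d$. So $\{O\con B_{i-1},\,O\ncon B_i\}$ is covered by the at most $(11d)^2$ events
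$$
E:=\{O\ncon B_i,\ V_j\geq v,\ V_{j+1}\leq vw^{1/5}\}\;,
$$
where $0\leq j<11d$ and $v=w^{s/10}/2$ for an integer $10\leq s\leq 11d$. We show that $\Pro[E]\leq 10\delta$. Since $3d\cdot(11d)^2\cdot 10\delta\leq\eta$, this implies~\eqref{eq:absorb}.

Let $g:=1/(vw^{1/5})$. Mark each vertex of $X_{j+1}$ independently with probability $1-e^{-g}$, and let $T$ consist of $B_i$ and the marked vertices. For each $x\in X_j$, independently insert the hub $\La_r(x)$ with probability $1-e^{-h}$. Let $\Psi(h)$ be the probability that $O\ncon T$ when these hubs may be used.

Take $h=1/v$, and let $\cC_O$ still denote the cluster without hubs. Condition on the hubs and the marks, and apply Lemma~\ref{lem:glue} to the union of the hubs. By~\eqref{eq:face},
$$
\Psi(1/v)\leq\delta+\Pro[\cC_O\text{ meets neither $T$ nor a hub}]\;.
$$
Given $E$, the set $\cC_O$ avoids $T$ and meets a hub with probability at least $e^{-1}(1-e^{-1})\geq 1/5$. Therefore
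\begin{align}\label{eq:E}
\Pro[E]/5\leq\Pro[\cC_O\text{ avoids $T$ and meets a hub}]\leq\delta+\Psi(0)-\Psi(1/v)\;.
\end{align}

It remains to show that the hubs have little effect. From now on connections may use hubs. Russo's formula gives
$$
-\Psi'(h)=\sum_{x\in X_j}\Pro[O\con\La_r(x),\ T\con\La_r(x),\ O\ncon T]\;.
$$
Fix $x$, condition on everything except the edges inside $\La_{2r}(x)\subseteq X_{j+1}$, and let $\pi$ be the conditional probability that $O\con T$. For $y,y'\in\La_r(x)$, under this conditioning,
$$
\Pro[O\con y,\ T\con y',\ O\ncon T]\leq\Pro[O\con y]\,\Pro[T\con y']\leq r^C\pi\;.
$$
The first inequality follows by revealing the cluster of $O$, and the second from Harris' inequality and Lemma~\ref{lem:box}. So the event corresponding to $x$ has conditional probability at most $r^C\min\{\pi,1-\pi\}$. By the Efron--Stein inequality, $\pi(1-\pi)$ is at most the conditional expected number of edges inside $\La_{2r}(x)$ that are pivotal for $O\con T$. Summing over $x$, we obtain $-\Psi'(h)\leq r^CI$, where $I$ is the expected number of pivotal edges inside $X_{j+1}$.

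We bound $I$ by a fluctuation argument in the spirit of~\cite{AKN}. Reveal the hubs and the edges that are not inside $X_{j+1}$. Grow the cluster of $O$ by querying one remaining incident edge at a time. Reveal the marks of its vertices as they are found, and stop when the cluster meets $T$ or is complete. The number $\nu$ of queries is at most $2d$ times the number of unmarked vertices of $X_{j+1}$ found before the first marked one, so $\Exp[\nu]\leq 2d/g$. Let $p:=1-e^{-t}$, and let $\omega_e$ indicate that $e$ is open. The procedure decides whether $O\con T$ and gives no information on the edges it does not query. Hence
$$
p(1-p)I=\Exp\Big[\mathbf 1_{O\con T}\sum_{e\subseteq X_{j+1}}(\omega_e-p)\Big]=\Exp\Big[\mathbf 1_{O\con T}\sum_{e\text{ queried}}(\omega_e-p)\Big]\leq\sqrt{p(1-p)\Exp[\nu]}\;,
$$
by the Cauchy--Schwarz inequality and the orthogonality of martingale increments. It follows that
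$$
\Psi(0)-\Psi(1/v)\leq r^Cg^{-1/2}v^{-1}=r^Cw^{1/10}v^{-1/2}\leq 2r^Cw^{-2/5}\leq\delta\;,
$$
provided that $A$ is large enough. By~\eqref{eq:E}, we conclude that $\Pro[E]\leq 10\delta$.
\end{proof}

In the second condition we allow the time to increase. In exchange, the ratios between the scales involved depend only on this increase.

\begin{lemma}\label{lem:criterion}
There exists $C_0=C_0(d)$ such that the following holds for all sufficiently small $\eps>0$ and all $t\leq 4/5$. Let $N_0(\eps):=\lceil\exp(C_0\log^2(1/\eps))\rceil$. If $\theta_{N_0(\eps)}(t)\geq\eps$, then some $L\in[1/\eps,N_0(\eps)]$ is a slab scale at time $t+C_0\eps$.
\end{lemma}

\begin{proof}
Write $\theta_s:=\theta_s(t)$. Let $K:=\lceil\eps^{-36d}\rceil$, $\delta_0:=\delta^\kappa/3$ and $j_0:=\lceil\delta_0^{-1}\log(1/\eps)\rceil$. For large $C_0$ we have $K^{3j_0}\leq N_0(\eps)$, and so $\theta_{K^{3j_0}}\geq\eps\geq(1-\delta_0)^{j_0}$. Hence there is $\rho=K^{3j}$ with $0\leq j<j_0$ such that
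\begin{align}\label{eq:plateau}
\theta_{K^3\rho}\geq(1-\delta_0)\theta_\rho\qquad\text{and}\qquad\theta_{K^3\rho}\geq\eps\;.
\end{align}
Let $r:=K\rho$, and let $J$ be the set of integers $s\in[-r,r]$ for which some $y$ with $y_1=s$ satisfies
$$
P_{t+\eps}[0\con y\text{ in }\La_{36dr}]\geq\eps^7\;.
$$
Note that $0\in J=-J$. We distinguish two cases according to the size of $J$. In each of them we choose $w\in\{r,Kr\}$, use the notation of Lemma~\ref{lem:steer}, and set $L:=8Mb$. Then $1/\eps\leq L\leq K^3\rho\leq N_0(\eps)$.

\medskip

\noindent\textbf{First case: $|J|\leq\eps^5r$.} Let $w:=r$, so that $6b=36dr$. Suppose that $D\supseteq O$ is a connected subset of $\Z^d$ which meets $B_{i-1}$. We claim that
\begin{align}\label{eq:sparse}
P_t[D\ncon B_i\text{ in }\La_{3b}(z)]\leq\exp(-\eps^{-2})\;.
\end{align}
In the proof of the claim, all connections are inside $\La_{3b}(z)$. For $a\in D\cap B_{i-1}$, some coordinate takes $r+1$ consecutive values on $D\cap\La_r(a)$. Using these values, greedily choose $q:=\lceil\eps^{-4}\rceil$ vertices $x_1,\dots,x_q\in D\cap\La_r(a)$ such that no two differ in that coordinate by an element of $J$. By symmetry and the definition of $J$, any two of them are connected at time $t+\eps$ with probability less than $\eps^7$. By Lemma~\ref{lem:steer}, $P_t[x_j\con B_i]\geq\theta_\ell/\kappa\geq\eps/\kappa$.

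Let $U$ be the cluster of $\{x_1,\dots,x_{j-1}\}$ at time $t$, and let $\pi(W):=P_t[x_j\con W]$ for a fixed set $W$. Given $U$, each edge leaving $U$ opens by time $t+\eps$ with probability $1-e^{-\eps}$. So Lemma~\ref{lem:sprinkle} gives
$$
\eps\,\Exp[\pi(U)]\leq P_{t+\eps}[x_j\con\{x_1,\dots,x_{j-1}\}]\leq q\eps^7\;,
$$
and thus $\Exp[\pi(U)]\leq 2\eps^2$. By Harris' inequality, this bound persists conditional on the decreasing event $U\cap B_i=\emptyset$. Given $U$, an open path avoiding $U$ joins $x_j$ to $B_i$ with probability at least $P_t[x_j\con B_i]-\pi(U)$. Therefore
$$
P_t[x_j\con B_i\mid\{x_1,\dots,x_{j-1}\}\ncon B_i]\geq\eps/\kappa-2\eps^2\geq\eps/(2\kappa)\;.
$$
The left side of~\eqref{eq:sparse} is thus at most $(1-\eps/(2\kappa))^q$, which proves the claim.

Fix $k$ and work in $R_k$. We raise the times of some edges in rounds, starting from $t$, and after each round we reveal only the current cluster $D$ of $O$. Given the past, the clocks of the edges that do not meet $D$ are unconditioned, and those of the edges leaving $D$ are conditioned only to exceed their current times. If $D$ meets $B_{i-1}$ and we raise the time of all edges in $\La_{3b}(z)$ by $\eps$, then by~\eqref{eq:sparse} and Lemma~\ref{lem:sprinkle} the new cluster meets $B_i$ with probability at least $1-e^{-1/\eps}$.

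To examine a site $v$ with a good neighbour $u$, move $z$ from $Lu$ to $Lv$ in $8M$ steps of length $b$, and perform $3d$ such rounds after each step. Call $v$ good if $D$ then meets $\La_b(Lv)$. This fails with conditional probability at most $24dMe^{-1/\eps}\leq\gamma$, so ($*$) applies. The time of each edge is raised in at most $C$ rounds. Hence $L$ is a slab scale at time $t+C\eps$.

\medskip

\noindent\textbf{Second case: $|J|>\eps^5r$.} Let $w:=Kr$ and $S:=\{2s:s\in J\}^d\subseteq\La_{2r}$. This set is invariant under the symmetries of the box, and $|S|\geq(\eps^5r)^d$. Applying~\eqref{eq:reflect} once in each coordinate, and passing through the origin, we obtain
\begin{align}\label{eq:hub}
P_{t+\eps}[y\con y'\text{ in }\La_{38dr}]\geq\eps^{28d}\qquad\text{for all }y,y'\in S\;.
\end{align}

We first check that $S$ satisfies~\eqref{eq:face}. Greedily choose at least $|S|/(5\rho)^d\geq\eps^{-2}$ vertices of $S$ at mutual distances larger than $2\rho$. At time $t$, let $Y$ count those that are connected to distance $\rho$, and let $Y'$ count those that are connected to distance $\rho$ but not to distance $K^3\rho$. Then $Y$ is binomial with mean $\mu\geq 1/\eps$, and $\Exp[Y']\leq\delta_0\mu$ by~\eqref{eq:plateau}. Since $K^3\rho\geq\ell+2r$, the inequalities of Chebyshev and Markov give
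$$
P_t[S\ncon\partial\La_\ell]\leq P_t[Y\leq\mu/2]+P_t[Y'\geq\mu/2]\leq 4\eps+2\delta_0\leq\delta^\kappa\;.
$$
So~\eqref{eq:face} holds at time $t$, and hence at time $t+\eps$.

Consider the model with edges at time $t+\eps$, hubs of shape $S$, and $\tau:=\eps^{30d}$. We show that it is absorbing. Fix $z$, an environment and $i$. Let $\cQ$ be the family of cubes all of whose vertices are within distance $w$ of $B_{i-1}$, and let $H$ be the union of their hubs. Conditioning on all hubs and using Lemma~\ref{lem:glue} and~\eqref{eq:face}, we obtain
$$
\Pro[O\con H,\ O\ncon B_i]\leq\delta\;.
$$

Let $D$ be the cluster of $O$ when the cubes of $\cQ$ are closed, so that $D$ is independent of $H$. If $O\con B_{i-1}$ and $O\ncon H$, then $D$ meets $B_{i-1}$ and avoids $H$. Condition on $D$ and suppose $a\in D\cap B_{i-1}$. Then $D$ contains a sequence with steps of length at most $4r$ that starts at $a$ and leaves $\La_w(a)$. So $D\cap\La_{w/2}(a)$ contains $\lfloor K/24\rfloor$ vertices at mutual distances larger than $8r$. For such a vertex $y$, the set $y-S$ meets at most $5^d$ cubes, and all of them lie in $\La_{3r}(y)$ and belong to $\cQ$. One of them carries a hub containing $y$ with probability at least $\tau|S|/(5r)^d\geq 5^{-d}\eps^{35d}$. These cubes are distinct for distinct $y$. Thus
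$$
\Pro[O\con B_{i-1},\ O\ncon H]\leq\exp(-5^{-d}\eps^{35d}\lfloor K/24\rfloor)\leq\delta\;.
$$
Summing the last two bounds over $i$ gives~\eqref{eq:absorb}, as $6d\delta\leq\eta$.

Fix $k$. By Lemma~\ref{lem:explore}, the edges of $R_k$ and the hubs of the cells with index in $[0,kM]^2$ connect $\La_L$ to $\La_L(kLe_1)$ with probability at least $1/2$. We now remove these hubs. For each of the cubes $Q$ involved, let $Q^+\subseteq R_k$ be the set of vertices within distance $38dr$ of $Q$. Every edge lies in at most $C_1=C_1(d)$ of these sets. One cube at a time, we discard the variable $Q$ and raise the time of every edge inside $Q^+$ by $\eps/C_1$.

This operation does not decrease the probability of the connection. To see this, condition on the other remaining hubs and on the clusters $A$ of $\La_L$ and $B$ of $\La_L(kLe_1)$, both taken without $Q$ and before the raise. We may assume that $A$ and $B$ are disjoint. The hub of $Q$ joins them with probability at most $\tau$, and it can only do so if $x+S$ meets both for some $x\in Q$. In that case, we use~\eqref{eq:hub} and apply Lemma~\ref{lem:sprinkle} in $Q^+$, first to $A\cap Q^+$ and then to $B\cap Q^+$. It follows that the raise joins $A$ and $B$ with probability at least $(\eps/C_1)^2\eps^{28d}\geq\tau$.

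At the end there are no hubs and every edge has time at most $t+2\eps$. So $L$ is a slab scale at time $t+2\eps$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:crit} and of Corollary~\ref{cor:torus}}\label{sec:proof}

We need the following results of Duminil-Copin and Tassion~\cite{DT}. For a finite set $W\ni 0$, let $\varphi_p(W):=p\sum\Pro_p[0\con x\text{ in }W]$, where the sum is over the edges $xy$ with $x\in W$ and $y\notin W$. Then
\begin{align}\label{eq:DT}
\frac{d}{dp}\Pro_p[0\con\partial\La_R]\geq\frac{1-\Pro_p[0\con\partial\La_R]}{p(1-p)}\,\min_{0\in W\subseteq\La_R}\varphi_p(W)\;.
\end{align}
If $0\in W\subseteq\La_R$, then $\Pro_p[0\con\partial\La_{k(R+1)}]\leq\varphi_p(W)^k$ for all $k\in\N$. Moreover, $\theta(p)\geq p-p_c$ for $p\geq p_c$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eps':=\eps/(2C_0+2)$ and $N_0:=N_0(\eps')$. Raising the time by some amount raises $p$ by at most that amount.

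\smallskip

\noindent\textbf{Below $p_c$:} By monotonicity we may take $p=p_c-\eps$. Suppose that $\varphi_p(W)\geq 1/2$ whenever $0\in W\subseteq\La_{N_0}$. Since $\varphi_p$ increases with $p$, \eqref{eq:DT} gives $\Pro_{p+\eps'}[0\con\partial\La_{N_0}]\geq 1-e^{-2\eps'}\geq\eps'$. By Lemma~\ref{lem:criterion}, there is an infinite cluster at $p+\eps/2<p_c$, which is a contradiction. Hence $\Pro_p[0\con\partial\La_{k(N_0+1)}]\leq 2^{-k}$ for all $k$. This proves (i) in this case, and summation gives $\Exp_p|\cC_0|\leq CN_0^d$, which is (ii).

\smallskip

\noindent\textbf{Above $p_c$:} As $\theta(p_c+\eps')\geq\eps'$, Lemma~\ref{lem:criterion} gives $L\in[1/\eps',N_0]$ which is a slab scale for every $p\geq p_c+\eps$. This proves (iii). For $j\geq 0$, let $k:=\max\{1,\lceil j/L\rceil\}$. Some vertex of $\La_L$ and some vertex of $\La_L(kLe_1)$ are connected in $R_k$ with probability at least $1/(2|\La_L|^2)$. By Lemma~\ref{lem:box} and Harris' inequality,
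\begin{align}\label{eq:line}
\Pro_p\big[0\con je_1\text{ in }[-3L,j+3L]^2\times[-3L,3L]^{d-2}\big]\geq L^{-C}\;.
\end{align}
Since $\theta(p)\geq 1/L$, there is also a vertex $y$ with $y_d=-3L$ such that
\begin{align}\label{eq:up}
\Pro_p[0\con y\text{ in }\La_{3L}]\geq L^{-C}\;.
\end{align}
Call a set $\{a\leq x_d\leq a+6L\}$ a \emph{layer}. By~\eqref{eq:line} with $j\to\infty$ and~\eqref{eq:up}, each vertex on the bottom of a layer is in an infinite cluster of that layer with probability at least $L^{-C}$.

We finish as in~\cite{CCN}. Partition $\{x_d\geq 0\}$ into layers and reveal the edges from the bottom up. Before revealing the edges inside a layer, select a vertex on its bottom that is already connected to $0$ through the edges with an endpoint below the layer, if there is one. If $\cC_0$ is finite and reaches $\{x_d=R\}$, then a vertex is selected in each of the first $\lceil R/(6L+1)\rceil$ layers, and none of these vertices is in an infinite cluster of its layer. This has probability at most $(1-L^{-C})^{R/(6L+1)}$. Summing over the $2d$ directions proves (i).
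\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Let $r$ be large and let $\ell=3dr^A$ be as in Lemma~\ref{lem:free}. If $P_{t_c}[\La_r\con\partial\La_\ell]>1-\delta^\kappa$, then by continuity the same holds at some time $t\in[t_c/2,t_c)$. Lemma~\ref{lem:free} gives a slab scale at time $t$, which is impossible. As $\ell\leq r^{A+1}$, the first statement follows.

A path from $0$ to $\partial\La_R$ crosses at least $c\log\log R-C$ edge-disjoint annuli with radii $r$ and $r^{A+1}$, where $r$ is large. This gives the second statement. For the third, we may assume that $\eps$ is small. We use $\theta(p_c+\eps)\leq\Pro_{p_c}[0\con\partial\La_R]+CR^d\eps$ with $R=\lceil\eps^{-1/(2d)}\rceil$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torus}]
Let $N_1:=\exp(C_2\log^2(1/\eps))$, with $C_2=C_2(d)$ large enough for Theorem~\ref{thm:main} and for the estimates below. Let $H:=\lceil N_1^2\log n\rceil$. If $c$ is small, then $H^4\leq m$ for large $n$.

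For (i), we use the bound $\Pro_p[|\cC_0|\geq s]\leq 2\exp(-s/(2\chi^2))$ of Aizenman and Newman, valid for $s>\chi^2$, where $\chi:=\Exp_p|\cC_0|$ (see~\cite[Theorem~6.75]{Gr}). By Theorem~\ref{thm:main}, $\chi\leq N_1$. For $s=4H<m/2$, the event has the same probability on the torus. A union bound gives $L_1<4H$ with probability at least $1-2/n$.

For (ii), let $R:=\lfloor\sqrt m\rfloor$. Then $\Exp[L_1]\leq|\La_R|+n\,\Pro_{p_c}[0\con\partial\La_R]$, and we apply Theorem~\ref{thm:crit} and Markov's inequality.

For (iii), call a subset $\{a\leq x_i\leq a+H\}$ of the torus a \emph{band}. A cluster \emph{crosses} the band if it contains an open path inside the band between its two sides. By~\eqref{eq:up} and by~\eqref{eq:line} with $j\leq m/2$, applied in each of the $d-1\geq 2$ directions parallel to a layer of the torus, any two vertices on the bottom of that layer are connected inside it with probability at least $L^{-C}\geq 1/N_1$. Fix two vertices on the bottom of a band and reveal the band layer by layer, selecting one vertex for each of them as above. Both are connected to the top inside the band, but not to each other, with probability at most $(1-1/N_1)^{\lfloor H/(6L+1)\rfloor}\leq n^{-4}$. So with probability $1-o(1)$ no band is crossed by two clusters.

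Call a vertex $x$ a \emph{junction} if it is connected inside $\La_{2H}(x)$ to $x+(H+1)e_i$ for every $i$. By~\eqref{eq:line}, this has probability at least $1/N_1$. Each hyperplane $\{x_i=a\}$ contains the centres of $H^2$ disjoint such boxes, so with probability $1-o(1)$ each of them contains a junction. The cluster of a junction in $\{x_i=a\}$ crosses the bands in direction $i$ that start at $a$ and at $a+1$, and it crosses a band in every other direction. Consequently, a single cluster crosses all bands. Every other cluster crosses none, and so has at most $H^d$ vertices.

On this event, the large cluster consists exactly of the vertices that are connected to distance $H$. By Theorem~\ref{thm:main}(i), their number has mean $\theta(p)n+O(1)$, and its variance is at most $n(4H+1)^d=O(n^{5/4})$. Since $\theta(p)\geq\eps=n^{-o(1)}$, Chebyshev's inequality completes the proof.
\end{proof}

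\end{document}
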